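\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\P{\mathrm{P}}
\def\E{\mathrm{E}}
\def\eps{\varepsilon}
\def\tO{\widetilde{O}}
\def\oV{\overline{V}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}

\begin{document}

\title{Motion in a Random Force Field\\ in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A particle obeys Newton's law in a static, isotropic, non-gradient Poisson force field in $\R^3$. We show that if the initial velocity is large, then with probability close to one the particle travels a distance $t^{4/3+o(1)}$ by time $t$, and its rescaled velocity converges to a self-similar diffusion started at the origin. Dolgopyat and Koralov proved this limit theorem in dimensions $d\ge4$. They conjectured it in dimension three, where the limiting diffusion is recurrent.
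\end{abstract}

\section{Introduction}

Consider a particle of unit mass in $\R^d$, acted on by a random force $F$ which does not depend on time. Its position $X(t)$ and velocity $V(t)=\dot X(t)$ are determined by
\begin{equation}\label{newton}
\ddot X(t)=F(X(t)),\qquad X(0)=0,\quad V(0)=v_0 .
\end{equation}
Suppose that $F$ is stationary and isotropic, has zero mean and short range correlations, and is not a gradient. At a large speed $v$ the particle receives about $v$ kicks per unit time, each of size $1/v$. If the kicks were independent, the velocity would diffuse, the speed would grow like $t^{1/3}$, and the distance from the origin like $t^{4/3}$. The question is whether this picture is correct when the field and $v_0$ are fixed and $t\to\infty$. We prove that it is correct in the physical dimension $d=3$, outside an event whose probability is small when $|v_0|$ is large. Such an event must be allowed for, since the particle may be trapped.

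Most of the earlier work concerns time intervals whose length is tied to a large parameter. Kesten and Papanicolaou \cite{KP} proved that for $d\ge3$ the process $V(|v_0|^3t)/|v_0|$ converges to a diffusion as $|v_0|\to\infty$. For gradient fields, the planar case was treated in \cite{DGL,KR2}, and somewhat longer times were reached in \cite{KR}. Results beyond the kinetic time scale for related models were obtained by Lutsko and T\'oth \cite{LT} and by Elboim, Gloria and Hern\'andez \cite{EGH}.

The limit $t\to\infty$ with $v_0$ fixed was studied by Dolgopyat and Koralov \cite{DK}. For Poisson fields and $d\ge4$ they showed that, on an event of probability close to one, $V(N^3t)/N$ converges as $N\to\infty$ to a diffusion started at the origin. Their proof rests on the transience of this diffusion: a particle which starts fast never becomes slow. They conjectured the same limit theorem for $d=2,3$, and noted that small velocities would require new ideas. Aguer, De Bi\`evre, Lafitte and Parris \cite{ADLP} predicted the exponents $1/3$ and $4/3$ in all dimensions from a random walk model. The analysis of a related Markov chain by Soret and De Bi\`evre \cite{SD} is also restricted to the transient case.

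For $d=3$ the limiting diffusion is recurrent, so we must allow the particle to slow down again and again. At speeds of order one there is no small parameter, and we know almost nothing about the motion. The main danger comes from the reversibility of (\ref{newton}). A particle which stops retraces its whole path, and a particle which is turned around with high accuracy retraces a long part of it. If slowdowns typically had this effect, the particle would shuttle between two slow regions and never accelerate. This is what happens for $d=1$.

We exclude retracing without describing the slow motion. Suppose that the particle slows down from speed $w$ and later comes back along its incoming track. We show that, in unexplored territory, nearby trajectories of speed $v$ separate exponentially on the length scale $v^{4/3}$. The track has length about $w^4$, so the outgoing particle must match the reversed incoming one with accuracy about $\exp(-w^{8/3})$. Now follow the two toward the middle of the time interval between them. With high probability the rest of that interval is spent below some speed $u\ll w$. By Liouville's theorem this part of the path is short, and it can magnify the error only by a factor of about $\exp(u^{8/3})$. Hence at the midpoint the velocity is exponentially close to its own negative. A second application of Liouville's theorem shows that such small velocities do not occur.

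Several of our tools have precedents. Renewing the field when no scatterer is near, and using rotation invariance against self-intersections, are ideas from \cite{DK}. Our rotations resemble the pivot moves for self-avoiding walks \cite{MS}. Coupling with a process which forgets the scatterers is the method of \cite{LT}, and our isolated times play the role of the relaxed times of \cite{EGH}. The length $v^{4/3}$ is known in the physics of branched flow \cite{Ka}.

\section{The Force Field}

We use the model of \cite{DK} with $d=3$. Fix $R,m>0$. Let $\mu$ be a probability measure on the smooth vector fields $f$ on $\R^3$ which are supported in the ball of radius $R$ about the origin and satisfy $\|f\|_{C^2}\le m$. Assume that $\mu$ is invariant under $f\mapsto-f$, and under $f\mapsto O^{-1}f(O\,\cdot)$ for every orthogonal matrix $O$. Let $\omega=\{(r_i,f_i)\}$ be a Poisson process with intensity $dr\,d\mu(f)$, let $\P$ be its law, and put
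\[
F(x)=\sum_i f_i(x-r_i).
\]
We call $(r_i,f_i)$ a scatterer with center $r_i$. Almost surely $F$ and its first two derivatives grow at most logarithmically, so (\ref{newton}) can be solved for all $t\in\R$.

Let $C_{ij}(x)=\E F^i(x)F^j(0)=\iint f^i(y+x)f^j(y)\,dy\,d\mu$. By isotropy $C_{ij}$ is even, and
\begin{equation}\label{adef}
a(v):=\int_{-\infty}^\infty C(tv)\,dt=\frac{\sigma^2P_v+\lambda^2(I-P_v)}{|v|},
\end{equation}
where $P_v$ is the orthogonal projection onto $v$. As in \cite{DK}, we assume that
\begin{equation}\label{nondeg}
\sigma>0,
\end{equation}
which rules out gradient fields. It follows that $\lambda>0$. Indeed, up to a common factor, $\sigma^2$ and $2\lambda^2$ are the integrals of $|\widehat f^{\,1}(k)|^2$ and $|\widehat f^{\,2}(k)|^2+|\widehat f^{\,3}(k)|^2$ over $f$ and over $k\perp e_1$. Rotating by a right angle about $k$ gives $\sigma^2\le2\lambda^2$.

Let $\Phi_t(\omega,v)$ be the pair consisting of the configuration seen from $X(t)$ and the velocity $V(t)$, when $V(0)=v$. The flow of (\ref{newton}) preserves $dx\,dv$, and $\P$ is translation invariant. Therefore
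\begin{equation}\label{liou}
\Phi_t\ \text{ preserves the measure }\ d\Pi=d\P(\omega)\,dv .
\end{equation}

\section{Formulation of the Main Result}

Let $\oV(t)$ be the diffusion in $\R^3\setminus\{0\}$ with generator
\[
L=\frac12\sum_{i,j}\frac{\partial}{\partial v_i}a_{ij}(v)\frac{\partial}{\partial v_j}.
\]
From (\ref{adef}) we get
\begin{equation}\label{Lpow}
L\log|v|=0,\qquad L|v|^\alpha=\tfrac12\sigma^2\alpha^2|v|^{\alpha-3}.
\end{equation}
Thus $\frac{2}{3\sigma}|\oV|^{3/2}$ is a Bessel process of dimension two. The direction of $\oV$ is an independent spherical Brownian motion run with the clock $\lambda^2\int|\oV|^{-3}dt$. As $\oV(0)\to0$, the law of $\oV$ converges to a rotation invariant law. Following \cite{DK}, we call this limit the diffusion started at the origin.

\begin{theorem}\label{main}
Let $d=3$ and assume (\ref{nondeg}). For every sufficiently large $v_0$ there is an event $\Omega_{v_0}$, with $\P(\Omega_{v_0})\ge1-(\log|v_0|)^{-1/2}$, such that the following hold.

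(a) On $\Omega_{v_0}$,
\[
\lim_{t\to\infty}\frac{\log|X(t)|}{\log t}=\frac43,\qquad
\lim_{t\to\infty}\frac{\log\max_{s\le t}|V(s)|}{\log t}=\frac13 .
\]

(b) Under $\P(\,\cdot\,|\,\Omega_{v_0})$, the processes $V(N^3t)/N$ converge in distribution in $C([0,\infty),\R^3)$, as $N\to\infty$, to the diffusion $\oV$ started at the origin.
\end{theorem}

Part (b) is the conjecture of \cite{DK} for $d=3$, with no additional assumption on the field. It has the following immediate consequence.

\begin{corollary}
Under $\P(\,\cdot\,|\,\Omega_{v_0})$, the processes $X(N^3t)/N^4$ converge in distribution to $\int_0^t\oV(s)\,ds$. As $t\to\infty$, the law of $|V(t)|^3/t$ converges to the exponential law with mean $9\sigma^2/2$.
\end{corollary}

\noindent{\bf Remark.} We do not settle the case $d=2$. Our proof uses the fact that $\log|\oV|$ is a local martingale, so that successive excursions of the speed have very different heights. In the plane, excursions of comparable heights follow one another, and the gap $u\ll w$ described in the Introduction is absent.

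\section{Auxiliary Processes}

\subsection{Scales and Terminology}

Throughout, $w$ is a large parameter, which should be thought of as the current speed. Put
\[
K=K(w)=e^{(\log\log w)^2},\qquad \theta_*=e^{-(\log w)^{9/10}},\qquad w_-=\theta_*w,\qquad D=\theta_*w^4 .
\]
Thus $K$ exceeds every power of $\log w$, while $1/\theta_*$ exceeds every power of $K$ and is $w^{o(1)}$. We also put
\[
Q=400,\qquad\theta_0=1/K,\qquad\theta_{j+1}=\theta_j^Q,\qquad\rho_j=\theta_{j+1}w^4\qquad(j=0,1,2).
\]
Positive constants $c,C$ depend only on the law of the field. We write $\tO(x)$ for $O(x\log^Cw)$. An event is \emph{negligible} if its probability is $O(w^{-A})$ for every $A$. It is \emph{rare} if its probability is $O((\log w)^{-A})$ for every $A$.

We need four notions for a path $x(t)$.
\begin{itemize}
\item A time interval is \emph{straight} if on it the velocity does not vanish, the curvature is at most $1/(100R)$, and any two velocities make an angle at most $1/10$.
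\item A \emph{contact} is a pair $s<t$ such that $|x(s)-x(t)|\le2R$ and $[s,t]$ is not straight.
\item A time $t$ is \emph{free} if no center is within distance $R$ of the particle at the times immediately following $t$.
\item A time $t$ is \emph{isolated} if there is $s_0\in[0,t)$ such that $[s_0,t]$ is straight, with $1/20$ in place of $1/10$, and $|x(s)-x(t)|>D$ for all $s\le s_0$.
\end{itemize}

\subsection{The Processes $Y(t)$ and $Z(t)$}

The particle $Y$ carries a finite list of \emph{active} scatterers and moves in the sum of their fields. A scatterer is deleted for good when its center leaves the ball of radius $R$ about $Y$. New scatterers $(r,f)$ are created on the boundary of this ball at the rate $(\dot Y\cdot n)_+\,dA(r)\,d\mu(f)$, where $n$ is the outer normal and $dA$ is the area. Together with its velocity and its list, $Y$ is a Markov process.

The particle $Z$ solves (\ref{newton}) in a Poisson field conditioned to have no centers within distance $R$ of the origin.

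Let $\cF_t$ be generated by the scatterers whose centers are within distance $R$ of $X[0,t]$. If $S$ is a stopping time, then given $\cF_S$ the scatterers outside this explored region form a Poisson process.

\begin{lemma}\label{couple}
Let $S$ be a stopping time, and condition on $\cF_S$.

(a) Start $Y$ from the position and velocity of $X$ at time $S$, with the scatterers within distance $R$ active. Then $X(S+\cdot)$ and $Y$ can be coupled to agree until there is a contact $(s,t)$ with $t>S$.

(b) If $S$ is free and $\dot Z(0)=V(S)$, then $X(S+\cdot)$ and $X(S)+Z$ can be coupled to agree until there is a contact $(s,t)$ with $s\le S<t$.
\end{lemma}

\begin{proof}
Suppose that $[s,t]$ is straight and that a point $r$ is within distance $R$ of both $X(s)$ and $X(t)$. Then $|X-r|^2$ is a strictly convex function of arc length on $[s,t]$, so $r$ is inside the moving ball at all intermediate times. Hence a point can leave the ball and re-enter it only through a contact.

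Until then, the points entering the ball are unexplored. They are swept at the rate $(V\cdot n)_+dA$, which proves (a). For (b), resample the scatterers in the explored region outside the ball about $X(S)$. This has no effect on the motion until a point of that region re-enters the ball.
\end{proof}

\subsection{Passing from One Scale to the Next}

In Section \ref{secstep} we shall define a set of speeds $\cG_w\subset[w,2w]$. A time $S$ is called \emph{$w$-admissible} if it is free and isolated, and
\[
|V(S)|\in\cG_w,\qquad S\le Kw^3,\qquad\max_{t\le S}|V(t)|\le2w .
\]

\begin{lemma}\label{step}
The following hold for large $w$.

(a) If $|v_0|=w$, then with probability at least $1-C(\log w)^{-9/10}$ there is a $4w$-admissible stopping time.

(b) Let $S$ be a $w$-admissible stopping time. Given $\cF_S$, with probability at least $1-2(\log w)^{-8/5}$ there are $w'\in\{4w,2Kw\}$ and a $w'$-admissible stopping time $S'\ge S+w^3/K^4$ such that $|X(t)|\ge\theta_*^Qw^4$ on $[S,S']$.
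\end{lemma}

We study $Y$ in Section \ref{secpre}. Lemma \ref{step} and part (a) of Theorem \ref{main} are proved in Section \ref{seclong}, and part (b) in Section \ref{secconv}.

\section{Preliminaries}\label{secpre}

We use $Y$ only for times up to $w^{10}$, and only while its speed lies in $[w^{1/2}/2,2w^2]$. Initially its list is empty or Poisson. We stop $Y$ if more than $\log w$ scatterers are active. In terms of arc length, scatterers are created at the constant rate $\pi R^2$, and each is deleted after a length at most $3R$. So this stopping is a negligible event, and we shall not mention it again. For the same reason, outside a negligible event,
\begin{equation}\label{free}
\begin{array}{c}
\text{there is a free time in every interval of length one,}\\
\text{and among any $\log^2w$ consecutive integers.}
\end{array}
\end{equation}

We use two facts about martingales. The first is Freedman's inequality \cite{Fr}: a martingale with jumps at most $b$ and predictable quadratic variation at most $\mathcal V$ moves by $x$ with probability at most $2\exp(-x^2/(2\mathcal V+2bx))$.

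The second concerns a real jump process $h$ with jumps at most $H$, variance rate $\gamma_t$, and drift at most $\gamma_t/(4H)$ in absolute value. For such a process,
\begin{equation}\label{confine}
\P\Big(\int\gamma_t\,dt\ \text{ reaches $zH^2$ before $h$ leaves }[-H,H]\Big)\le Ce^{-cz}.
\end{equation}
Indeed, $h^2$ has drift at least $\gamma_t/2$ before the exit. So from any state the expected remaining integral is at most $8H^2$, and (\ref{confine}) follows by iteration.

\subsection{Behavior of $\dot Y(t)$}

Let $U(t)$ be the velocity with which $Y$ would leave its active scatterers if no new ones were created after time $t$. Then $U$ is a pure jump process, $U-\dot Y=\tO(1/|U|)$, and $U=\dot Y$ at free times.

\begin{lemma}\label{gen}
The jumps of $U$ have size $O(1/|U|)$ and occur at rate $O(|U|)$. The drift of $U^i$ is $\frac12\sum_j\partial_ja_{ij}(U)+\tO(|U|^{-4})$. The covariance rate of $U$ is $a(U)+\tO(|U|^{-3})$.
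\end{lemma}

\begin{proof}
Suppose that $(r,f)$ is created when the particle is at the origin with velocity $v$, and let $F_0$ be the field of the active scatterers. For $|\alpha|\le1$ let $x_\alpha(t)$, $0\le t\le4R/|v|$, be the trajectory in the field $F_0+\alpha f(\cdot-r)$, and let $J(\alpha)$ be its final velocity. The jump of $U$ is $J(1)-J(0)$. If $f$ is replaced by $-f$, it is $J(-1)-J(0)$. The variational equations give $x_\alpha(t)=vt+\tO(|v|^{-2})$, $\partial_\alpha^2x_\alpha=\tO(|v|^{-4})$, and
\[
\partial_\alpha x_\alpha(t)=\int_0^t(t-s)f(vs-r)\,ds+\tO(|v|^{-4}).
\]
Consequently
\begin{align*}
J'(\alpha)&=\int f(vt-r)\,dt+\tO(|v|^{-3}),\\
J''(\alpha)&=2\iint_{s<t}(t-s)\nabla f(vt-r)f(vs-r)\,ds\,dt+\tO(|v|^{-5}).
\end{align*}
Integrate against the creation rate, and substitute $y=vs-r$, for which $dy=(v\cdot n)_+dA\,ds$. The first formula gives the covariance rate. Since $\mu$ is symmetric, the drift is the integral of $\frac12(J(1)+J(-1))-J(0)$. Up to $\tO(|v|^{-4})$, its $i$-th component is
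\[
\sum_j\int_0^\infty u\,(\partial_jC_{ij})(uv)\,du=\frac12\sum_j\partial_ja_{ij}(v).
\]
Replacing $v$ by $U$ does not change the order of the errors.
\end{proof}

\begin{lemma}\label{speed}
Let $v=|\dot Y(0)|\in[w^{1/2},w^2]$.

(a) If $T\ge1$, $1\le z\le\log w$ and $z^2T\le10^{-4}v^3$, then
\[
\P\Big(\max_{t\le T}|\dot Y(t)-\dot Y(0)|\ge z\sqrt{T/v}\Big)\le Ce^{-cz^2}.
\]

(b) Let $w^{1/2}\le\alpha\le v\le\beta\le w^2$. The speed reaches $\alpha$ before $\beta$ with probability at most $\frac{1+\log(\beta/v)}{\log(\beta/\alpha)}$, and $\beta$ before $\alpha$ with probability at most $\frac{1+\log(v/\alpha)}{\log(\beta/\alpha)}$. The exit time from $(\alpha,\beta)$ exceeds $z\beta^3$ with probability at most $Ce^{-cz}$.

(c) If $N=w^{1+o(1)}$ and $\dot Y(0)/N\to\bar v\ne0$, then $\dot Y(N^3t)/N$ converges in distribution to $\oV$ started at $\bar v$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{gen} and Freedman's inequality. By Lemma \ref{gen} and (\ref{Lpow}), the drifts of $\log|U|$, $|U|^{-1}$ and $|U|^3$ are, respectively, $\tO(|U|^{-5})$, $(\sigma^2/2+o(1))|U|^{-4}$ and $9\sigma^2/2+o(1)$. Thus $\pm\log|U|-|U|^{-1}$ are supermartingales, which gives the exit probabilities. The mean exit time from any state is at most $C\beta^3$, which gives its tail. Part (c) follows from Lemma \ref{gen} by the standard diffusion approximation \cite[Section 7.4]{EK}, localized to compact subsets of $\R^3\setminus\{0\}$. The localization can be removed because $\oV$ reaches neither $0$ nor $\infty$ in finite time.
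\end{proof}

Apply (a) with $z=\log w$ at all integer times. Outside a negligible event we obtain
\begin{equation}\label{slow}
|\dot Y(t')-\dot Y(t)|\le C\log w\,\sqrt{|t'-t|/v}\qquad\text{for }\ 1\le|t'-t|\le v^3/\log^3w,
\end{equation}
whenever $v=|\dot Y(t)|\in[w^{1/2},w^2]$.

For $\theta\in[\theta_*,1/K]$, a \emph{$\theta$-window} is a time interval of length $\theta^4w^3$ on which the speed is at least $\theta w/2$. By (\ref{slow}), the velocity on a $\theta$-window is constant up to a relative error $\tO(\theta^{1/2})$. Also by (\ref{slow}), if the speed at time $t$ is at least $\theta w$, then the intervals of length $\theta^4w^3$ on either side of $t$ are $\theta$-windows.

\subsection{Hitting a Prescribed Set of Speeds}

Liouville's theorem will only give information about most speeds. The next lemma shows that this is enough.

\begin{lemma}\label{hit}
There is $\eps_0>0$ with the following property. Let $\cG\subset[w,2w]$ have measure at least $(1-\eps_0)w$, and let $|\dot Y(0)|\le w$. Then the event that the speed reaches $2w$ before any free time with speed in $\cG$ is rare.
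\end{lemma}

\begin{proof}
Let $E_k$ be the kinetic energies in the successive free flights with speeds in $[w,2w]$. Each scatterer changes the energy by $O(1)$, and the number of scatterers between two free flights has exponential tails. So $E_{k+1}-E_k$ has exponential tails, uniformly in the past. Its conditional mean is $O(w^{-2})$, since $|U|^2$ has drift $O(1/w)$ and the mean duration of a cycle is $O(1/w)$.

Take the velocity along $e_1$. Given the next scatterer, with probability at least $c$ no other is created while it is active. The change of energy is then $\int f^1(x,b)\,dx+O(w^{-2})$, in the $C^1$ norm with respect to the uniformly distributed impact parameter $b$. By (\ref{nondeg}), this compactly supported function of $b$ is not constant for a set of $f$ of positive measure. Its second derivatives are bounded. So there are a square of values of $b$ and a set of $f$ of positive measure on which one of its partial derivatives is bounded away from zero. Hence the law of $E_{k+1}-E_k$ dominates a measure of mass $c_0$ on $[-C_0,C_0]$ with density at most $C_0$. In particular, its variance is bounded below.

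By Taylor's formula there is $C_1$ such that, for any level $E$, the sequence $|E_k-E|^{1/2}$ is a supermartingale while $C_1\le|E_k-E|\le w$. If $\eps_0$ is small, we can choose $E\in[w^2,3w^2/2]$ so that the energies within $C_0+C_1$ of $E$ which do not correspond to $\cG$ have measure at most $c_0/(2C_0)$.

Outside a negligible event all increments are at most $\log^2w$, so the sequence comes within $\log^2w$ of $E$ before the speed reaches $2w$. From there it comes within $C_1$ of $E$, before moving away by $w$, with probability $1-\tO(w^{-1/2})$. The next speed then belongs to $\cG$ with probability at least $c_0/2$. If it does not, we try again. The probability of having no success in $\log w$ attempts is $O(w^{-c})$.
\end{proof}

\subsection{Near Self-Intersections of $Y(t)$}

Let the speed of $Y$ start in $[w_-,K^2w]$, and let $\tau_*$ be its exit time from this interval. Let $\Gamma$ be a fixed curve of length at most $K^9w^4$ which ends at $Y(0)$; it may be a single point. We regard $\Gamma$ as the past of $Y$, and denote its points by $Y(s)$, $s\le0$.

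\begin{lemma}\label{pivot}
Let $\theta\in[\theta_*,1/K]$. With probability at least $1-\theta$,
\begin{equation}\label{apart}
|Y(s)-Y(t)|>\theta^Qw^4
\end{equation}
for all $s<t\le\tau_*$ such that $[s,t]\cap[0,\tau_*]$ contains a $\theta$-window.
\end{lemma}

\begin{proof}
Outside a negligible event $\tau_*\le K^7w^3$. Then the path has length at most $\theta^{-9}w^4$, and the speed $v$ on a window lies in $[\theta w/2,\theta^{-2}w]$. Let $\pi_i$ be the first free time after $i\theta^{70}w^3$, where $i\le\theta^{-77}$. Let $p_i$ and $e_i$ be the position and the unit tangent at time $\pi_i$. We shall rotate the future of the path about three of these tangent lines.

(I) We first show that the rotations move every point in three independent directions. Namely, outside a negligible event, for every window, every $x$ with $|x-Y(0)|\le\theta^{-9}w^4$, and every unit vector $n$, there is $\pi_i$ in the window such that
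\begin{equation}\label{span}
|n\cdot(e_i\times(x-p_i))|\ge\theta^{27}w^4 .
\end{equation}
It suffices to prove this, with a factor of two to spare, for fixed $x$ and $n$ and a fixed integer starting time. One then takes a union over a net of polynomial size.

Put $k(t)=n\times(Y(t)-x)$, and fix a unit vector $e\perp n$. By Lemma \ref{gen}, $e\cdot U$ accumulates a variance of at least $c\theta^6w^2$ in the first quarter of the window. By (\ref{confine}), $|e\cdot U|\ge\theta^4w$ at some time in that quarter. By (\ref{slow}), $e\cdot Y$ then changes by at least $\theta^{14}w^4/2$ during the next $\theta^{10}w^3$ units of time. At one end of this interval we have $|k|\ge\theta^{14}w^4/4$.

During the following $\theta^{17}w^3$ units of time, $|k|$ changes by a factor $1+o(1)$. The angular momentum $k\cdot U$ has variance rate at least $c|k|^2/v$ and drift $O(|k|/v^2)$. It accumulates a variance of at least $c\theta^{47}w^{10}$. By (\ref{confine}), it reaches the size $\theta^{24}w^5$. By (\ref{free}) and (\ref{slow}), it changes by at most $\theta^{25}w^5$ before the next $\pi_i$. Dividing by the speed, we get (\ref{span}).

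Apply (\ref{span}) three times, each time with $n$ orthogonal to the vectors $e_i\times(x-p_i)$ already found. This gives three times $\pi_i$ in the window for which these vectors have determinant at least $\theta^{81}w^{12}$ in absolute value.

(II) Let $\rho=\theta^Qw^4$. Mark the endpoints of the whole path, including $\Gamma$, and the points at which the arc length is a multiple of $\rho$. If (\ref{apart}) fails, then there are marked times $s'\le s$ and $t'\ge t$ with $|Y(s')-Y(t')|\le3\rho$.

Fix the numbers of the two marks and three indices $i$, and consider the event that the three times $\pi_i$ lie in $[s',t']$. Rotate the path after each of them about the tangent line, by independent uniform angles $\phi_1,\phi_2,\phi_3$. By the Markov property and isotropy, this preserves the law of $Y$. It does not change the speed, the times $\pi_i,s',t'$, or the point $Y(s')$.

For a fixed path, the map from the angles to $Y(t')$ is a trigonometric polynomial of degree one in each angle. By B\'ezout's theorem, a point has a bounded number of nondegenerate preimages. The partial derivatives of the map are the vectors $e_i\times(Y(t')-p_i)$ of the rotated path. By the area formula, the probability that $|Y(s')-Y(t')|\le3\rho$ and the Jacobian is at least $\theta^{81}w^{12}$ is at most $C\rho^3\theta^{-81}w^{-12}$.

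There are $O(\theta^{-231})$ triples of indices and $O(\theta^{-18}w^8/\rho^2)$ pairs of marks. The total probability is $O(\theta^{-330}\rho/w^4)=O(\theta^{70})$.
\end{proof}

\begin{corollary}\label{nocontact}
Suppose that $\Gamma$ is a single point, or a path whose final time is isolated and whose final velocity is $\dot Y(0)$. Then the existence of a contact $(s,t)$ with $0<t\le\tau_*$ is a rare event.
\end{corollary}

\begin{proof}
Every subinterval of $[0,\tau_*]$ of length $\theta_*^4w^3$ is a $\theta_*$-window, and the direction changes by $o(1)$ on it. By Lemma \ref{pivot}, only pairs with $s<0<t<\theta_*^4w^3$ remain. For these, $|Y(t)-Y(0)|=o(D)$. If $|Y(s)-Y(t)|\le2R$, then $s$ lies on the final straight part of $\Gamma$, and $[s,t]$ is straight.
\end{proof}

\section{Long Time Behavior of $X(t)$}\label{seclong}

\subsection{Consequences of Liouville's Theorem}

Let $\nu$ be the joint law of the field and the initial velocity of $Z$, when the speed is uniform in $[w,2w]$ and the direction is uniform. Until Section \ref{secstep}, probabilities refer to $\nu$. Since $\nu\le Cw^{-3}\Pi$, (\ref{liou}) gives
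\begin{equation}\label{L1}
\E_\nu\int_0^T\psi(\dot Z(t))\,dt\le\frac{CT}{w^3}\int_{\R^3}\psi(v)\,dv\qquad(\psi\ge0)
\end{equation}
and, for every measurable set $\mathcal E$ and $0<h\le T$,
\begin{equation}\label{L2}
\nu\big(\Phi_{ih}\in\mathcal E\text{ for some integer }0\le i\le T/h\big)\le\frac{CT}{hw^3}\,\Pi(\mathcal E).
\end{equation}
These bounds hold whatever the particle does at small speeds.

Outside a negligible event, every ball of radius $R$ within distance $w^{10}$ of the origin contains at most $\log w$ centers. This region then contains $Z[0,w^4]$. Under $\Pi$, given the initial velocity, the particle can be coupled with $Y$ as long as its path is straight. Hence, by (\ref{L2}) with $h=1$, properties (\ref{free}) and (\ref{slow}) hold for $Z$, outside a negligible event, at all times up to $w^4$ at which the speed is in $[w^{1/2},w^2]$. Moreover, outside a negligible event,
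\begin{equation}\label{nostop}
|\dot Z(t)|\ge e^{-w}\qquad\text{for }0\le t\le w^4 .
\end{equation}
Indeed, otherwise the speed stays below $2e^{-w}$ for a time $ce^{-w}/\log w$, whereas by (\ref{L1}) the expected time spent there is $O(we^{-3w})$.

\subsection{Divergence of Nearby Trajectories}

We need an upper and a lower bound, with the same exponent, for the rate at which trajectories separate. Let $g(v)=1$ for $|v|\le2w^{1/2}$ and $g(v)=|v|^{-1/3}$ otherwise. Put
\[
B(s,t)=K\Big(1+\int_s^tg(\dot Z(u))\,du\Big).
\]
Distances between states are measured in the phase space $\R^6$.

\begin{lemma}\label{upper}
Outside a negligible event the following holds for all $0\le s<t\le w^4$ such that $|\dot Z|\le w^2$ on $[0,t]$. If a solution in the same field is within $\delta\le e^{-w-B(s,t)}$ of $Z$ at time $s$, then it stays within $\delta e^{B(s,t)}$ of $Z$ on $[s,t]$.
\end{lemma}

\begin{proof}
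Divide $[s,t]$ into steps. A step which starts at speed $v$ lasts one unit of time if $v\le w^{1/2}$, and $v^{1/3}$ units otherwise. There are at most $1+2\int g$ steps. So it suffices to show that each step multiplies the distance by at most $\exp(\log^Cw)$. For steps of the first kind this is Gronwall's inequality.

On a step of the second kind, let $A(u)$ be the integral of $\nabla F(Z)$ from the beginning of the step to time $u$. For the process $Y$, a scatterer contributes the integral of $\nabla f$ along the tangent line at its creation, plus $\tO(v^{-3})$. The main term is $O(1/v)$ and has conditional mean zero. There are $O(v^{4/3})$ scatterers, and the incomplete passages contribute $\tO(1/v)$. By Freedman's inequality,
\[
|A|\le\alpha:=v^{-1/3}\log^2w
\]
outside a negligible event. By (\ref{L2}) with $h=1$, the same holds for all steps of $Z$.

Let $(\xi,\dot\xi)$ solve the linearized equation, and put $p=\dot\xi-A\xi$. Then $\dot\xi=p+A\xi$ and $\dot p=-Ap-A^2\xi$. So $|\xi|+|p|/\alpha$ grows at a rate at most $2\alpha$, and the derivative of the flow over the step is at most $\exp(\log^Cw)$. For a distance $\delta'\le e^{-w}$ at the beginning of the step, the error of linearization is at most $\delta'^2\exp(Cv^{1/3}\log w)\le\delta'$.
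\end{proof}

For $j=1,2$, a \emph{cylinder of type $j$} is a set which, in suitable Euclidean coordinates $(x,y)\in\R\times\R^2$, has the form
\[
\mathcal C=\{0\le x\le2\Lambda,\ |y|\le\Lambda\},\qquad\Lambda=\rho_j/100 .
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{lower}
Let $\mathcal C$ be a cylinder of type $j$. Fix the scatterers with centers outside $\mathcal C$, with at most $\log w$ of them in any ball of radius $R$ near $\mathcal C$. Let the scatterers inside $\mathcal C$ be Poisson. Consider two solutions which start on the plane $x=-R$ toward $\mathcal C$, with $|y|\le\Lambda/10$, $|dy/dx|\le K^{-1/3}$, and speeds in $[\theta_jw/2,K^2w]$. Write them as graphs $y_1(x)$, $y_2(x)$, and let $\delta(x)$ be the distance between their states on the plane with coordinate $x$. Outside a negligible event, uniformly in these data, either
\[
\max_{x\le\Lambda}|y_1(x)-y_2(x)|>10D\qquad\text{or}\qquad\delta(\Lambda)\ge\exp\Big(\frac{\Lambda}{K^3w^{4/3}}\Big)\,\delta(-R).
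\]
\end{lemma}

We apply this to the past and the future of a single trajectory. Fix a family of $w^{O(1)}$ cylinders which approximates, with accuracy $w^{-10}$, every cylinder of either type within distance $w^9$ of the origin. For an integer time $n$, place the origin at $Z(n)$, and consider the two solutions
\[
u\mapsto Z(n+u),\qquad u\mapsto Z(n-u),\qquad u\ge0 .
\]
If $Z(n)$ is farther than $R$ from $\mathcal C$, their first arrivals within distance $R$ of $\mathcal C$ are determined by $\dot Z(n)$ and the scatterers outside $\mathcal C$. Under $\Pi$ the scatterers inside are independent of these data. Therefore, by (\ref{L2}), the following holds outside a negligible event.
\begin{equation}\label{fresh}
\parbox{0.84\textwidth}{For every integer $0\le n\le w^4$ with $|\dot Z(n)|\le w$ and every cylinder of the family, if the two first arrivals satisfy the hypotheses of Lemma \ref{lower}, then its conclusion holds.}
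\end{equation}

\subsection{Recovery after a Slowdown}

Let $\tau$ be the exit time of $|\dot Z|$ from $(w_-,8w)$, and let $T_0=w^3/K^4$ be the length of a $\theta_0$-window. We say that $Z$ \emph{slows down} if $|\dot Z(\tau)|=w_-$. We say that it then \emph{recovers} if there is a free and isolated integer time $\tau'\in(\tau,K^4w^3]$ such that
\[
|\dot Z(\tau')|\ge\theta_1w,\qquad\max_{t\le\tau'}|\dot Z(t)|\le Kw,
\]
and $Z[\tau,\tau']$ lies within distance $\rho_0/2$ of $Z[T_0,\tau]$. The last condition means that the particle gets clear of its own track before it can follow that track back to the start.

\begin{lemma}\label{recover}
The probability that $Z$ slows down and does not recover is at most $(\log w)^{-7/4}$.
\end{lemma}

\begin{proof}
We discard the negligible events above and assume that $Z$ slows down. In steps (I) and (II) we discard some further events. The rest of the proof is deterministic.

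\medskip\noindent
(I) \emph{The descent and the slow part.} We use Lemmas \ref{couple}, \ref{speed} and \ref{pivot} and Corollary \ref{nocontact}. Outside a rare event, $\tau\le w^3\log K$, and (\ref{apart}) holds for $Z$ on $[0,\tau]$ with $\theta=\theta_0,\theta_1,\theta_2$.

For $j=1,2,3$, let $I_j$ be the set of times in $[0,K^4w^3]$ at which the speed is at most $4\theta_jw$. By (\ref{L1}) and Markov's inequality, outside a rare event,
\begin{equation}\label{budget}
|I_j|\le K^5(\theta_jw)^3,\quad\int_{I_j}|\dot Z|\,dt\le K^5(\theta_jw)^4,\quad\int_{I_j}g(\dot Z)\,dt\le K^5(\theta_jw)^{8/3}.
\end{equation}
Let $\tau_1$ be the first time after $\tau$ at which the speed is $\theta_3w$. By (\ref{budget}), $\tau_1\le2w^3\log K$, and $Z[\tau,\tau_1]$ has length $o(\rho_2)$.

\medskip\noindent
(II) \emph{The ascent.} We show that, except with probability $C(\log K)^3(\log w)^{-9/5}$, the speed first reaches $Kw$ at a time $\tau_2\le K^4w^3$, and (\ref{apart}) holds for $Z$ on $[\tau_1,\tau_2]$ with $\theta=\theta_1,\theta_2$.

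Let $\tau_-$ be the last time before $\tau_1$ at which the speed is $w_-$. Let $t_*$ be the first multiple of $h=w_-^3/\log K$ after $\tau_-$. Outside a rare event, the speed stays below $2w_-$ on $[\tau_-,t_*]$. To see this, put $h'=w_-^3/\log^4w$. By (\ref{slow}), the speed is $(1+o(1))w_-$ up to the first multiple of $h'$ after $\tau_-$. By Lemma \ref{speed}(a), the states with such a speed whose velocity changes by $w_-/100$ within time $h$ have $\Pi$-measure $O(w_-^3K^{-c})$. Now (\ref{L2}), with spacing $h'$ and $T=3w^3\log K$, gives the probability $\tO(K^{-c})$.

Let $\mathcal E$ be the set of states with speed in $[w_-,2w_-]$ for which one of the following happens by the time the speed leaves $(w_-,Kw)$:
\begin{itemize}
\item the speed reaches $\theta_3w$, and then exits at $w_-$;
\item (\ref{apart}) fails for $\theta_1$ or $\theta_2$, or the exit time exceeds $(Kw)^3\log K$.
\end{itemize}
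For a given initial velocity the second event is rare. By Lemma \ref{speed}(b), applied twice, the first has probability at most
\[
\frac{C}{\log(\theta_3/\theta_*)}\cdot\frac{C\log K}{\log(K/\theta_*)}\le\frac{C\log K}{(\log w)^{9/5}},
\]
apart from the rare event that the coupling with $Y$ fails. Thus $\Pi(\mathcal E)\le Cw_-^3\log K\,(\log w)^{-9/5}$. By (\ref{L2}) with spacing $h$ and $T=3w^3\log K$, the state at time $t_*$ belongs to $\mathcal E$ with probability at most $C(\log K)^3(\log w)^{-9/5}$. After $t_*$ the speed does reach $\theta_3w$ before $w_-$, so our assertion follows.

Note that no independence between the descent and the ascent has been claimed.

\medskip\noindent
(III) \emph{An isolated time.} Let $\tau'$ be the first free integer time in $[\tau_1,\tau_2]$ at which the speed is at least $\theta_1w$ and the distance to $Z[0,\tau_1]$ exceeds $D$. If there is none, put $\tau'=\tau_2$. By (\ref{free}),
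\begin{equation}\label{near}
{\rm dist}(Z(t),Z[0,\tau_1])\le2D\quad\text{ if }\ t\in[\tau_1,\tau']\ \text{ and }\ |\dot Z(t)|\ge2\theta_1w .
\end{equation}
By (\ref{budget}), the remaining parts of $Z[\tau,\tau']$ have total length $o(\rho_0)$. Hence $Z[\tau,\tau']$ lies within $\rho_0/2$ of $Z[0,\tau]$.

The diameter of $Z[0,\tau]$ is at most $8w^4\log K$. By (\ref{slow}), the particle is displaced by more than $K^3w^4$ just before $\tau_2$. Therefore $\tau'<\tau_2$. The time $\tau'$ is isolated, by its definition and by (\ref{apart}) for the $\theta_1$-window ending at $\tau'$.

Let $\mathcal N_1$ and $\mathcal N_2$ be the closed $\rho_0/2$-neighborhoods of $Z[0,T_0]$ and $Z[6T_0,\tau]$. If $Z[\tau,\tau']$ avoids $\mathcal N_1$, then $Z$ recovers. We assume that it meets $\mathcal N_1$ and derive a contradiction.

\medskip\noindent
(IV) \emph{The particle runs backward along its track.} By (\ref{slow}), the velocity on $[0,10T_0]$ equals $\dot Z(0)$ up to a relative error $\tO(K^{-2})$. Put
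\[
H(t)=\frac{Z(t)\cdot\dot Z(0)}{|\dot Z(0)|^2T_0},
\]
so that $H(t)=t/T_0+o(1)$ on that interval. By (\ref{apart}), $\mathcal N_1$ and $\mathcal N_2$ are disjoint. Let $t''$ be the first time after $\tau$ at which $Z\in\mathcal N_1$, and let $t'$ be the last time before $t''$ at which $Z\in\mathcal N_2$. On $[t',t'']$ the particle is within $\rho_0/2$ of $Z[0,6T_0]$. By (\ref{apart}) again, $H(t')\ge5-o(1)$, while $H(t'')\le1+o(1)$.

By (\ref{budget}), the total variation of $H$ on $I_1$ is $o(1)$. So there is $t\in(t',t'')$ such that
\[
2.5\le H(t)\le3.5,\qquad H'(t)<0,\qquad|\dot Z(t)|\ge4\theta_1w .
\]
The arc of length $\rho_1$ which follows $Z(t)$ ends before $t''$. It lies in a $\theta_1$-window and outside $\mathcal N_2$. By (\ref{near}), it stays within $2D$ of $Z[0,6T_0]$. Both curves are nearly straight, and $D\ll\rho_1/K$. Hence their directions agree up to sign, with an error $o(K^{-1/3})$. Since $H'(t)<0$, they are opposite. Choose $s\in[2T_0,4T_0]$ with $|Z(s)-Z(t)|\le2D$.

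\medskip\noindent
(V) \emph{Applying the lower bound.} More generally, let $j\in\{1,2\}$, $s\in[0,\tau]$ and $t\in[\tau_1,\tau_2]$. Suppose that both speeds are at least $\theta_jw$, that $|Z(s)-Z(t)|\le2D$, and that the velocities have opposite directions up to $o(K^{-1/3})$. Fix an integer $n\in[\tau,\tau_1]$. Take a cylinder of type $j$ from our family, with axis along $-\dot Z(s)$, such that $Z(s)$ is within distance one of $(-R,0)$ or of $(\Lambda,0)$.

We claim that the passages near $s$ and $t$ are the first arrivals at this cylinder of the backward and forward solutions issued from time $n$. Indeed, the cylinder lies within $\rho_j/10$ of both $Z(s)$ and $Z(t)$. By (\ref{apart}), the descent after the $\theta_j$-window which starts at $s$ is farther than $\rho_j$ from $Z(s)$. This includes $Z(\tau)$, so the short path $Z[\tau,\tau_1]$ also stays away from the cylinder. Likewise, the ascent before the $\theta_j$-window which ends at $t$ is farther than $\rho_j$ from $Z(t)$. On the two windows the path is nearly parallel to the axis. This proves the claim, and (\ref{fresh}) applies to the two passages.

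For $s\le t$, let $\delta(s,t)$ be the distance between $(Z(s),\dot Z(s))$ and $(Z(t),-\dot Z(t))$. Put
\[
M=\theta_2w^{8/3}/K^4 .
\]
For the pair found in (IV), take $j=1$ and $Z(s)$ near $(-R,0)$. The two graphs stay within $3D$ of each other, so the second alternative of Lemma \ref{lower} holds. Also $\delta(\Lambda)\le w^5$. Thus the times $s_0<t_0$ at which the two passages cross the plane $x=-R$ satisfy
\[
\delta(s_0,t_0)\le e^{-M}.
\]

\medskip\noindent
(VI) \emph{Moving toward the middle.} Starting from $(s_0,t_0)$, we increase $s$ and decrease $t$ by moves of two kinds until $s=t$. We shall see that $\delta(s,t)\le e^{-M/2}$ throughout.

Suppose that $|\dot Z(s)|\ge2\theta_2w$. Then $|\dot Z(t)|\ge\theta_2w$, so neither time is in $[\tau,\tau_1]$. The velocities are nearly opposite, so $[s,t]$ contains a $\theta_2$-window. By (\ref{apart}), $s$ and $t$ cannot both belong to the descent, or both to the ascent. We are therefore in the situation of (V) with $j=2$. Take a cylinder with $Z(s)$ near $(\Lambda,0)$. The value of $B$ for the passage through it is $O(K\rho_2(\theta_2w)^{-4/3})=o(M)$. Lemma \ref{upper}, applied to the solution $u\mapsto Z(s+t-u)$, shows that the two graphs stay within distance one of each other. So the second alternative of Lemma \ref{lower} holds, and
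\[
\delta(-R)\le e^{-w}\delta(\Lambda)\le\delta(s,t).
\]
We replace $s$ and $t$ by the times of crossing the plane $x=-R$. This move does not increase $\delta(s,t)$. It uses a length of at least $\Lambda/2$ of the descent, so there are only $w^{o(1)}$ such moves.

Suppose instead that $|\dot Z(s)|<2\theta_2w$. Increase $s$ and decrease $t$ at the same rate, until $s=t$ or $|\dot Z(s)|=2\theta_2w$. By Lemma \ref{upper}, this multiplies $\delta(s,t)$ by at most $e^B$, where $B$ is computed on the interval covered by $s$. These intervals are disjoint subsets of $I_2$. By (\ref{budget}), the sum of the corresponding values of $B$ is at most
\[
w^{o(1)}+K^6(\theta_2w)^{8/3}=o(M).
\]

So the bound $\delta(s,t)\le e^{-M/2}$ persists, and the procedure ends with $s=t$. At that time $2|\dot Z(s)|=\delta(s,s)\le e^{-M/2}$. Since $M=w^{8/3-o(1)}$, this contradicts (\ref{nostop}).
\end{proof}

\subsection{Proof of Lemma \ref{step} and of Theorem \ref{main}(a)}\label{secstep}

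Let $\cG_w$ be the set of initial speeds in $[w,2w]$ for which $Z$ slows down without recovering with probability at most $(\log w)^{-8/5}$. By Lemma \ref{recover} and Markov's inequality, $\cG_w$ has measure $(1-o(1))w$. Hence Lemma \ref{hit} applies to it.

\begin{proof}[Proof of Lemma \ref{step}]
Let $S$ be $w$-admissible. The past $\Gamma=X[0,S]$ has length at most $2Kw^4$. Couple $X(S+\cdot)$ with $Z$, translated to $X(S)$, and couple $Z$ with $Y$. Outside a rare event the three agree up to time $\tau\le w^3\log K$, and (\ref{apart}) holds for $\theta_0$ and $\theta_*$ with the past $\Gamma$.

Suppose that the speed at time $\tau$ is $8w$, and put $w'=4w$. By Lemma \ref{hit}, outside a rare event a free flight with speed in $\cG_{w'}$ begins before $\tau$. The $\theta_0$-window which ends at that moment lies after $S$. By (\ref{apart}), all points before this window are at a distance greater than $\rho_0$, which exceeds $D(w')$. So this moment is $w'$-admissible.

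Suppose that $Z$ slows down. By Lemma \ref{speed}(b), this has probability at most $C(\log w)^{-9/10}$. Since $|V(S)|\in\cG_w$, after discarding an event of probability at most $(\log w)^{-8/5}$ we may assume that $Z$ recovers. Let $\tau'$ be the first time at which it does. By (\ref{apart}), $Z[T_0,\tau]$ is farther than $\rho_0$ from $\Gamma$. Hence $Z[\tau,\tau']$ is farther than $\rho_0/2$ from $\Gamma$. By Lemma \ref{couple}(b), $X(S+\cdot)$ agrees with $Z$ up to time $\tau'$, and $S+\tau'$ is free and isolated for $X$.

From time $S+\tau'$ we couple $X$ with a new copy of $Y$. The past now has length at most $K^6w^4$, and the speed is in $[\theta_1w,Kw]$. By Lemma \ref{speed}(b), the speed falls to $w_-$ before reaching $4Kw$ with conditional probability at most $C\log K\,(\log w)^{-9/10}$. Thus the probability of two slowdowns is at most $C\log K\,(\log w)^{-9/5}$. If the speed reaches $4Kw$, we argue as in the first case with $w'=2Kw$. Outside a rare event, the total elapsed time is at most
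\[
Kw^3+K^4w^3+(4Kw)^3\log K\le Kw'^3 .
\]

Let $S'$ be the first beginning of a free flight after $S+T_0$ which is admissible for one of the two values of $w'$. We have shown that $S'$ exists with the required probability. It remains to bound $|X|$ from below on $[S,S']$. On the first $\theta_*$-window after $S$ or after $S+\tau'$, isolation gives $|X|\ge D/2$. On $[S+\tau,S+\tau']$ we have $|X|\ge\rho_0/2$. At all other times (\ref{apart}) gives $|X|\ge\theta_*^Qw^4$. This proves (b).

Part (a) follows from the first case above, with $S=0$ and $\Gamma$ a single point. Here $X$ is coupled directly with $Y$, and the event of a slowdown is discarded.
\end{proof}

Apply Lemma \ref{step}(a), and then apply (b) repeatedly. This produces $w_n$-admissible times $S_n$, where $w_1=4|v_0|$ and $4w_n\le w_{n+1}\le2K(w_n)w_n$. Let $\Omega_{v_0}$ be the event that every step succeeds. Then
\[
1-\P(\Omega_{v_0})\le\frac{C}{(\log|v_0|)^{9/10}}+\sum_{n\ge1}\frac{2}{(\log(4^n|v_0|))^{8/5}}\le\frac{C}{(\log|v_0|)^{3/5}} .
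\]
On $\Omega_{v_0}$, for $t\in[S_n,S_{n+1}]$, we have
\[
t=w_n^{3+o(1)},\qquad\max_{s\le t}|V(s)|=w_n^{1+o(1)},\qquad|X(t)|=w_n^{4+o(1)} .
\]
This proves part (a) of Theorem \ref{main}.

\section{The Convergence in Distribution}\label{secconv}

For large $N$, let $n$ be the first index with $w_n\ge N/K(N)^{3/2}$, and write $w=w_n$, $S=S_n$. Let $A_N$ be the event that the construction succeeds up to this index. Then $A_N$ is determined at time $S$, it contains $\Omega_{v_0}$, and $\P(A_N\setminus\Omega_{v_0})\to0$. It is therefore enough to prove the convergence conditionally on $\cF_S$, uniformly on $A_N$.

We have $w\le2N/K(N)^{1/2}$. Hence $S=o(N^3)$, and $|V|=o(N)$ on $[0,S]$. On the other hand, $K(w)^2w/N\to\infty$. By Lemma \ref{couple} and Corollary \ref{nocontact}, with probability tending to one, $X(S+\cdot)$ agrees with $Y$ until the speed leaves $[w_-,K^2w]$.

Fix $\eps>0$. By Lemma \ref{speed}(b), the speed reaches $\eps N$ before $w_-$ with probability $1-o(1)$. The time this takes exceeds $\eps N^3$ with probability at most $Ce^{-c/\eps^2}$. From that moment on, by Lemma \ref{speed}(c), the rescaled velocity is asymptotically distributed as $\oV$ started on the sphere of radius $\eps$. In particular, on any bounded interval of rescaled time the speed stays in $[w_-,K^2w]$ with probability tending to one.

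Thus $V(N^3t)/N$ stays in the ball of radius $\eps$ during an initial interval, whose length is at most $\eps$ with high probability, and then follows $\oV$. Letting $N\to\infty$ and then $\eps\to0$, we obtain the diffusion started at the origin. This completes the proof of Theorem \ref{main}.

\section{Appendix}

Here we prove Lemma \ref{lower}. Write $f=(f^1,f^\perp)$ in the coordinates of the cylinder, and let
\[
\varphi(y)=\varphi_f(y)=\int f^\perp(x,y)\,dx .
\]
For every unit vector $e\in\R^2$ we have $\iint(e\cdot\varphi)^2\,dr\,d\mu=\lambda^2>0$. A nonzero compactly supported function cannot be periodic, or constant in some direction. Therefore
\begin{equation}\label{ell}
\iint(e\cdot\nabla\varphi(r)y)^2dr\,d\mu\ge c|y|^2,\qquad
\iint|\varphi(r+y)-\varphi(r)|^2dr\,d\mu\ge c\min(|y|^2,1).
\end{equation}

\subsection{The Limiting Linear System}

Let $(\Xi,W)$ be a Brownian motion whose first component is a $2\times2$ matrix and whose second is a vector in $\R^2$. Let its covariance be given by the second moments of $(\nabla\varphi(r),\varphi(r))$ with respect to $dr\,d\mu$. Invariance under the rotation by $\pi$ about the axis shows that $\Xi$ and $W$ are independent. Consider the system
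\begin{equation}\label{lin}
dy=p\,dt,\qquad dp=d\Xi\,y+\eta\,dW,\qquad d\eta=0
\end{equation}
for $\zeta=(y,p,\eta)\in\R^5$, and let $\mathcal A$ be its generator.

\begin{lemma}\label{lyap}
There is a smooth function $G$ on $\R^5\setminus\{0\}$ such that $G(\zeta)-\log|\zeta|$ is homogeneous of degree zero and $\mathcal AG\ge c$.
\end{lemma}

\begin{proof}
We use Furstenberg's theorem \cite{Fu} in the following form \cite[Part A, Chapter III]{BL}. Consider i.i.d.\ matrices of determinant one whose norms have a finite logarithmic moment. Suppose that the closed group generated by their support is noncompact and preserves no finite union of nonzero proper subspaces. Then their products $\Psi_n$ satisfy $n^{-1}\E\log|\Psi_nz|\to\gamma>0$, uniformly in unit vectors $z$.

Let $\Psi_t\in SL_4(\R)$ be the fundamental matrix of (\ref{lin}) for $\eta=0$. Let $\mathcal X$ be the linear space supporting $\Xi(1)$. By (\ref{ell}), $\mathcal Xy=\R^2$ for $y\ne0$. Put
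\[
\Sigma_t(y,p)=(y+tp,p),\qquad N_A(y,p)=(y,p+Ay).
\]
By the support theorem \cite{SV}, the support of $\Psi_1$ contains $\Sigma_{1-t}N_A\Sigma_t$ for all $t\in[0,1]$ and $A\in\mathcal X$. The generated group is therefore noncompact, and it contains the connected groups $\{\Sigma_{-t}N_A\Sigma_t:A\in\mathcal X\}$. These preserve each maximal member of an invariant finite union of subspaces. If such a member contains $(y,p)\ne0$, then it contains $(-tb,b)$ for all $b\in\R^2$ and all $t\in[0,1]$ with $y+tp\ne0$. Hence it is $\R^4$, and Furstenberg's theorem applies.

For general $\eta$ we have $(y_n,p_n)=\Psi_n(y_0,p_0)+\eta\beta_n$, where $\beta_n=\int_0^n\Psi_n\Psi_t^{-1}(0,dW)$. Given $\Xi$, this is a centered Gaussian vector. For a centered Gaussian vector $\beta$ and a fixed vector $b$, projecting onto a line gives
\[
\E\log|b+\beta|\ge\max\big(\log|b|,\tfrac12\log\E|\beta|^2\big)-C .
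\]
Also $\E(|\beta_n|^2\,|\,\Xi)\ge\lambda^2\int_0^1|\Psi_n\Psi_t^{-1}(0,e)|^2dt$ for a unit vector $e$. By Jensen's inequality we conclude that $\E\log|\zeta_n|\ge\gamma n-o(n)$, uniformly in $|\zeta_0|=1$. Fix $n$ for which this is at least one, and put
\[
G(\zeta_0)=\frac1n\int_0^n\E\log|\zeta_t|\,dt .
\]
This function is smooth, because the fundamental matrix of (\ref{lin}) and its inverse have moments of all orders. Finally, $\mathcal AG(\zeta_0)=n^{-1}\E\log(|\zeta_n|/|\zeta_0|)\ge1/n$.
\end{proof}

\subsection{Proof of Lemma \ref{lower}}

(I) \emph{A jump process.} Use $x$ as the independent variable. With $p=dy/dx$, $q=(dx/dt)^{-2}$ and $\eta=\log q$, Newton's equation becomes
\[
y'=p,\qquad p'=q(F^\perp-pF^1),\qquad\eta'=-2qF^1 .
\]
Reveal the scatterers in $\mathcal C$ in the order of their first coordinate $\xi\in[0,\Lambda+R]$. In the field revealed by the moment $\xi$, particle $i$ continues along a line once it passes $x=\xi+R$. Let $z_i(\xi)=(y_i,p_i,\eta_i)$ be the parameters of this line, with $y_i$ evaluated at $x=\xi$. The true state on the plane $x=\xi-R$ is related to $z_i(\xi)$ by a map which is the same for both particles. This map moves positions by $O(1)$, and it is bi-Lipschitz with constant $w^{O(1)}$.

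Between scatterers $dy_i/d\xi=p_i$, while $p_i$ and $\eta_i$ are constant. In terms of the parameters of the tangent line, the equation in the slab $|x-\xi|\le R$ has a right-hand side of size $\tO(q)$ in $C^2$. So adding a scatterer $f$ with center $(\xi,r)$ changes $z$ by
\begin{equation}\label{jump}
q\,J_f(y-r,p)+\tO(q^2),
\end{equation}
and the first derivatives of the remainder in $z$ are also $\tO(q^2)$. Here $J_f$ is linear in $f$ and bounded in $C^2$. Its $p$-component at $p=0$ is $\varphi_f(y-r)$. The jump vanishes unless $|y-r|\le2R$. By the symmetry of $\mu$, the first term in (\ref{jump}) has mean zero.

Let $\bar q$ be the larger of the two initial values of $q$. Our hypotheses give $\bar q\sqrt\Lambda\le K^{-2}$. By Freedman's inequality, outside a negligible event the slopes stay below $2K^{-1/3}$ and each $\eta_i$ changes by $o(1)$. We stop the process if this fails, or if a ball of radius $R$ contains more than $2\log w$ centers.

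\medskip\noindent
(II) \emph{Small separations.} Let $\Delta$ denote the difference between the two particles. Put
\[
\ell=q_1(0)^{-2/3},\qquad\zeta=(\Delta y,\ell\Delta p,\Delta\eta).
\]
Then $\ell=w^{4/3+o(1)}$ and $\ell\le2K^{8/3}w^{4/3}$. All jumps of $\zeta$ are $o(1)$. We may assume that $\zeta(0)\ne0$.

Let $\eps$ be a small constant, and suppose that $|\zeta|\le\eps$. By (\ref{jump}), the jump of $\zeta$ is
\[
\ell^{-1/2}\Big[\big(0,\ \nabla\varphi(y_1-r)\Delta y+\Delta\eta\,\varphi(y_1-r),\ 0\big)+O\big((\eps+o(1))|\zeta|\big)\Big].
\]
Its mean per unit length is $\tO(\ell q_1^2|\zeta|)=o(|\zeta|/\ell)$. The derivatives of $G$ of order $k$ are $O(|\zeta|^{-k})$. By Taylor's formula, the drift of $G(\zeta)$ is
\[
\ell^{-1}\big(\mathcal AG+O(\eps)+o(1)\big).
\]
Fix $\eps$ so that this is at least $c/\ell$.

Choose a smooth nondecreasing function $\chi$ with $\chi'\le1$, and a constant $\eps'>0$, such that $\chi(G)=G$ for $|\zeta|\le2\eps'$ and $\chi(G)$ is constant for $|\zeta|\ge\eps/2$. The drift of $\chi(G(\zeta))$ is at least $c/\ell$ when $|\zeta|\le\eps'$, and at least $-C/\ell$ everywhere. Its jumps are $O(\ell^{-1/2})$ and occur at a bounded rate. So its martingale part is $o(\Lambda/\ell)$ outside a negligible event.

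Consequently there is a constant $\kappa>0$ such that one of two things happens. Either $\chi(G(\zeta))$ increases by at least $\kappa\Lambda/\ell$, or
\begin{equation}\label{often}
|\zeta(\xi)|>\eps'\quad\text{on a set of $\xi$ of measure at least }4\kappa\Lambda .
\end{equation}
In the first case $\log|\zeta|$ increases by at least $\kappa\Lambda/\ell-C$, which gives the second alternative of the lemma. It remains to show that (\ref{often}) implies the first alternative, outside a negligible event.

\medskip\noindent
(III) \emph{Separations of order one and larger.} Put $\psi=\min(1,|\Delta y|^2+|\Delta\eta|^2)$. We claim that (\ref{often}) implies
\begin{equation}\label{psi}
\psi\ge(\log w)^{-9}\quad\text{on a subset of $[0,(1-\kappa)\Lambda]$ of measure at least }\kappa\Lambda/2 .
\end{equation}
This is clear if $|\Delta\eta(0)|\ge1$. Otherwise $q_1$ and $q_2$ are comparable. Divide the range of $\xi$ into intervals of length $\ell/\log^4w$. By Freedman's inequality, $\ell\Delta p$ oscillates by $O(1/\log w)$ on each of them, and the jumps of $\Delta y$ add up to at most $w^{-1/2}$.

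Suppose that $|\zeta|>\eps'$ at some point of such an interval. If $\ell|\Delta p|\ge\eps'/2$ there, then $\Delta y$ moves with nearly constant velocity, and $|\Delta y|\ge c/\log^4w$ on half of the interval. If not, then $|\Delta y|$ or $|\Delta\eta|$ is at least $\eps'/4$ on the whole interval. This proves (\ref{psi}).

By (\ref{ell}),
\begin{multline*}
\iint|q_2\varphi(y_2-r)-q_1\varphi(y_1-r)|^2dr\,d\mu\\
=2\lambda^2(q_1-q_2)^2+q_1q_2\iint|\varphi(r+\Delta y)-\varphi(r)|^2dr\,d\mu\ \ge\ c\,\bar q^{\,2}\psi .
\end{multline*}
The jump of $\Delta p$ differs from $q_2\varphi(y_2-r)-q_1\varphi(y_1-r)$ by $O(\bar qK^{-1/3})$. By (\ref{psi}), $\Delta p$ therefore accumulates a variance of at least $\bar q^{\,2}\Lambda/\log^{10}w$ on $[0,(1-\kappa)\Lambda]$.

Let $H=\bar q\sqrt\Lambda/K$. The total drift of $\Delta p$ is $\tO(\bar q^{\,2}\Lambda)=o(H)$. Apply (\ref{confine}), with $3H$ in place of $H$, to the components of the martingale part. Outside a negligible event we find a point of $[0,(1-\kappa)\Lambda]$ at which $|\Delta p|\ge H$. By Freedman's inequality, $\Delta p$ changes by $o(H)$ over the following length $\Lambda/K^3$. At one end of this interval, therefore,
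\[
|\Delta y|\ge\frac{H\Lambda}{5K^3}\ge\frac{\Lambda^{3/2}}{5K^8w^2}\ge\theta_3^2w^4\gg D .
\]
This is the first alternative of Lemma \ref{lower}. \qed

\end{document}
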